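# Leaf degrees and Sylvester's sequence: a short proof of the sharp volume bounds for Gorenstein Fano varieties of Picard number one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bie and Yu proved that a $\mathbb Q$-factorial Gorenstein canonical Fano fourfold of Picard number one has volume at most $3528$, with equality only for $\mathbb P(1,1,12,28,42)$. We give a short proof that uses no theory of Fano threefolds and works in every dimension $n\ge4$. We also find the optimal gap below $3528$, and we reprove their terminal bound $648$ with its equality case.

## 1. Introduction

Throughout, $X$ is a complex $\mathbb Q$-factorial Gorenstein Fano variety of dimension $n\ge4$, with canonical singularities and $\rho(X)=1$. Put $H=-K_X$ and $V=H^n$.

Sylvester's sequence $2,3,7,43,\dots$ is defined by $s_1=2$ and $s_{r+1}=t_r+1$, where $t_r=s_1\cdots s_r$. It satisfies $\sum_{i\le r}1/s_i=1-1/t_r$.

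**Theorem A.** *Put $t=t_{n-1}$. Then $V\le 2t^2$, with equality if and only if*
$$X\simeq\mathbb P(1,1,2t/s_{n-1},\dots,2t/s_1).$$
*For $n=4$ this says that $V\le3528$, with equality if and only if $X\simeq\mathbb P(1,1,12,28,42)$.*

**Theorem B.** *If $n=4$ and $V>2646$, then $X\simeq\mathbb P(1,1,12,28,42)$. The value $2646$ is attained by $\mathbb P(1,2,18,42,63)$.*

**Theorem C.** *If $n=4$ and $X$ is terminal, then $V\le648$, with equality if and only if $X\simeq\mathbb P(1,1,1,1,2)$.*

These weighted projective spaces are well formed, and each weight divides the sum of the weights. They are therefore Gorenstein and canonical, and they have the stated volumes. The only singularity of $\mathbb P(1,1,1,1,2)$ is the terminal point $\frac12(1,1,1,1)$. So only the bounds and the uniqueness statements need proof.

### Previous results

Prokhorov [Pr] proved the bound $72$ for Gorenstein canonical Fano threefolds. Nill [Ni, Theorem A′] proved Theorem A for toric $X$ and conjectured it for all Gorenstein canonical Fano varieties. Balletti, Kasprzyk and Nill [BKN] extended it to all toric canonical Fano varieties.

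Beyond the toric case, the best results we know are those of Bie and Yu [BY]. They proved Theorem A for $n=4$, Theorem B under the stronger hypothesis $V\ge3130$, and Theorem C.

Their proof of the bound $3528$ uses generic ampleness of the tangent sheaf, a structure theorem for two-dimensional leaves, polyhedral base changes of a pencil, and Liu's theorem on indices of Fano threefolds [Li]. Their equality case also uses Prokhorov's theorem, the Jahnke–Radloff classification, singular Riemann–Roch, and two computations of section rings. Their terminal theorem uses orbifold Chern class inequalities and projective flatness.

### What is new

Our proofs use none of those ingredients, and they quote no result of [BY]. To our knowledge, Theorem A for $n\ge5$ and the constant in Theorem B are also new.

The simplification comes from two observations.

1. Let $\lambda_1\ge\dots\ge\lambda_n$ be the Harder–Narasimhan (HN) slopes of $T_X$, normalized to have sum $1$. The degree $\ell_r$ of a general leaf of an HN term of rank $r<n$ satisfies
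$$\frac1{\lambda_{r+1}+\dots+\lambda_n}\ \le\ \ell_r\ \le\ \frac1{\lambda_1\cdots\lambda_r}.$$
The upper bound is the new point. It shows that the slopes obey the product–sum inequalities that govern unit fractions [IK, So, Ni], and the volume bound follows.

2. In the equality case the leaves form a flag. This flag makes a certain divisor on a weighted blow-up nef, and one application of vanishing then computes the section ring.

We keep several ideas from [BY]: the normalized slopes, majorization, and the comparison of two adjunction formulas on a leaf. Other debts are noted where they occur. We do not treat their supplementary bound $1024$, which assumes a finite non-Cartier locus.

The proof of Theorem A occupies Sections 2–5. Sections 6 and 7 prove Theorems B and C and are independent of each other.

## 2. Set-up

We use the negativity lemma [KM, Lemma 3.39] and the following standard facts.

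* **Restriction** [Fl]. The HN filtration of $T_X$ with respect to $H$ restricts to the HN filtration of $T_X|_C$. Here $C$ is a general complete intersection curve of members of $|mH|$, $m\gg0$.
* **Bundles on curves** [La, §6.4]. Tensor products and symmetric powers of semistable bundles are semistable. A bundle with positive HN slopes is ample.
* **Algebraicity** [BM, Bo], in the form of [KST, Theorem 1]. Suppose a foliation is regular along a complete curve $C\subset X_{\rm reg}$ and its restriction to $C$ is ample. Then its leaves through points of $C$ are algebraic.
* **Kawamata–Viehweg vanishing.** Let $M$ be an integral $\mathbb Q$-Cartier divisor on a projective klt variety, with $M-K$ nef and big. Then $H^i(M)=0$ for $i>0$.

In particular $H^1(\mathcal O_X)=0$, so every divisor on $X$ is $\mathbb Q$-linearly equivalent to a rational multiple of $H$.

Write the HN slopes of $T_X|_C$, repeated according to rank, as $\lambda_i\,(H\cdot C)$, with $\lambda_1\ge\dots\ge\lambda_n$. Then $\sum\lambda_i=1$. Put
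$$\tau_r=\lambda_{r+1}+\dots+\lambda_n .$$
Call $r\in\{1,\dots,n-1\}$ a *break* if $\lambda_r>\lambda_{r+1}$ and $\lambda_r>0$. We will see that the second condition is automatic.

Let $r$ be a break and let $\mathcal F\subset T_X$ be the HN term of rank $r$. Then $c_1(\mathcal F)\equiv(1-\tau_r)H$. The bracket $\wedge^2\mathcal F\to T_X/\mathcal F$ vanishes because $2\lambda_r>\lambda_{r+1}$. Hence $\mathcal F$ is a foliation, and its general leaves are algebraic.

Choose a projective resolution $\pi:X'\to X$ on which $\mathcal F$ is induced by a morphism $f:X'\to T$ with connected fibres onto a smooth projective variety. One resolution can serve all breaks. Let $F$ be a general fibre of $f$, and put
$$h=\pi^*H,\qquad \ell_r=h^r\cdot F .$$
Let $G$ be the normalization of $\pi(F)$. A prime divisor of $F$ is contracted by $F\to G$ exactly when its intersection with $h^{r-1}$ is zero.

A general $C$ lies in the open set over which $\pi$ is an isomorphism, so we also regard it as a curve in $X'$.

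Let $A$ be a general very ample divisor on $T$. Then $\pi_*f^*A\sim_{\mathbb Q}aH$ for some $a>0$. Pulling back gives
$$ah\sim_{\mathbb Q}f^*A+Z,\qquad Z\ge0\ \text{ and $\pi$-exceptional}.\tag{1}$$

## 3. The degree of a leaf

### The upper bound

The following lemma is the section count behind the algebraicity theorem [BM, Bo], with the leading constant retained.

**Lemma 1.** *Let $C$ be a smooth projective curve in a connected complex manifold $\Lambda$ of dimension $r+1$. Suppose its normal bundle $N$ has HN slopes $\mu_1,\dots,\mu_r>0$. Let $\Lambda\to Y$ be a holomorphic map with Zariski dense image, where $Y$ is a projective variety of dimension $r+1$. Then every nef $\mathbb Q$-Cartier divisor $M$ on $Y$ satisfies*
$$M^{r+1}\le\frac{(M\cdot C)^{r+1}}{\mu_1\cdots\mu_r}.$$

*Proof.* Put $e=M\cdot C$, and let $m$ be sufficiently divisible. Pull the sections of $mM$ back to $\Lambda$ and filter them by their order along $C$. This gives
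$$h^0(Y,mM)\le\sum_{j\ge0}h^0\big(C,\operatorname{Sym}^jN^*\otimes\mathcal O_C(mM)\big).$$
The $j$-th bundle has HN slopes $me-\alpha\cdot\mu$, where $\alpha\in\mathbb Z_{\ge0}^r$ and $|\alpha|=j$.

A semistable bundle of slope $s<0$ has no sections. If $s\ge0$, twisting down by $\lfloor s\rfloor+1$ points shows that $h^0\le(s+1)\cdot\text{rank}$. Therefore
$$h^0(Y,mM)\le\sum_{\alpha\cdot\mu\le me}(me-\alpha\cdot\mu+1)=\frac{(me)^{r+1}}{(r+1)!\,\mu_1\cdots\mu_r}+O(m^r).$$
Since $M$ is nef, the left side is $M^{r+1}m^{r+1}/(r+1)!+O(m^r)$. ∎

**Proposition 2.** *At every break, $\ell_r\,\lambda_1\cdots\lambda_r\le1$.*

*Proof.* Let $Y$ be the component of $C\times_TX'$ that dominates $C$. Its general fibre over $C$ is a general fibre of $f$. Let $h_Y$ be the pullback of $h$ to $Y$.

The foliation is regular along $C$. Near the diagonal copy of $C$, consider the pairs $(c,y)$ with $y$ on the local leaf through $c$. They form a connected manifold $\Lambda\subset Y$ of dimension $r+1$, in which $C$ has normal bundle $\mathcal F|_C$. Lemma 1 gives the second inequality in
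$$\ell_r\,(H\cdot C)\ \le\ h_Y^{r+1}\ \le\ \frac{H\cdot C}{\lambda_1\cdots\lambda_r}.\tag{2}$$

For the first inequality, pull (1) back to $Y$. Since $C$ misses $Z$, the pullback of $Z$ is effective and $f^*A\cdot C=a(H\cdot C)$. So the pullback of $f^*A$ is numerically equivalent to $a(H\cdot C)$ fibres of $Y\to C$. Intersect with $h_Y^r$ and divide by $a$. ∎

### The lower bound

Let $\xi$ be a nonzero rational $r$-vector field tangent to $\mathcal F$. It is a rational section of the determinant of the foliation, both on $X$ and on $X'$. Define $\pi$-exceptional divisors
$$\Delta=\operatorname{div}_{X'}\xi-\pi^*\operatorname{div}_X\xi=\sum\delta_EE,\qquad R=K_{X'}-\pi^*K_X=\sum R_EE .$$
The divisor $\Delta$ does not depend on $\xi$. The $R_E$ are nonnegative integers, because $X$ is canonical and Gorenstein. On the general fibre,
$$-K_F\equiv\big((1-\tau_r)h+\Delta\big)|_F,\qquad K_F\sim(R-h)|_F.\tag{3}$$
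Put $\deg E=h^{r-1}\cdot E\cdot F\in\mathbb Z_{\ge0}$. Adding the two formulas gives
$$\tau_r\ell_r=\sum_E(R_E+\delta_E)\deg E.\tag{4}$$

The next lemma is a form of [JLL, Proposition 3.5]. We give a direct proof, which amounts to l'Hôpital's rule.

**Lemma 3.** *If $E$ is a $\pi$-exceptional prime divisor with $\deg E>0$, then $\delta_E\ge1$.*

*Proof.* The hypothesis implies that $E$ dominates $T$ and that $E\to X\times T$ is generically finite onto its image. Let $\operatorname{Spec}S\subset X$ be an affine open set meeting $\pi(E)$. Choose a transcendence basis $u_1,\dots,u_{n-r}$ of $\mathbb C(T)$. Then choose $y_2,\dots,y_r\in S$ so that $(y,u)$ restricts to a transcendence basis of $\mathbb C(E)$.

Let $z$ be a local equation of $E$. Then $(z,y,u)$ are étale coordinates at the generic point of $E$. We take
$$\xi=\partial_z\wedge\partial_{y_2}\wedge\dots\wedge\partial_{y_r},$$
which has order zero along $E$.

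After shrinking $\operatorname{Spec}S$ around the generic point of $\pi(E)$, we have $m\operatorname{div}_X\xi+\operatorname{div}\psi=0$ there, for some $m\ge1$ and $\psi\in\mathbb C(X)$. Put $\theta=\psi^{1/m}$, and let $S'$ be the integral closure of $S$ in the field $\mathbb C(X)(\theta)$. In codimension one, $S'$ is étale over $S$ and $\theta\xi$ is regular. Contract $\theta\xi$ with $dy_2\wedge\dots\wedge dy_r$. Since $S'$ is normal, we find that
$$v=\theta\,\partial_z\quad\text{satisfies}\quad v(S')\subset S'.$$

Expansion along $E$ embeds $\mathbb C(X)(\theta)$ in $\overline{\mathbb C(y,u)}((z^{1/m}))$, where $\partial_z$ acts termwise. Elements of $S'$ have order $\ge0$, and $\operatorname{ord}\theta=\delta_E$.

Suppose $\delta_E<1$. Write $u_j=\varphi/\chi$ with $\varphi,\chi\in S'$ and $\operatorname{ord}\chi$ minimal. Since $v(u_j)=0$, we have $v(\varphi)=u_jv(\chi)$. If $\operatorname{ord}\chi>0$, then $v(\chi)$ is nonzero of order $\operatorname{ord}\chi+\delta_E-1$, which contradicts minimality. So $\operatorname{ord}\chi=0$.

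Thus $u_j|_E$ is a quotient of constant terms of elements of $S'$, and so it is algebraic over $\mathbb C(\pi(E))$. The $y_i|_E$ lie in that field. Hence $\dim\pi(E)=n-1$, a contradiction. ∎

**Proposition 4.** *At every break, $\tau_r\ell_r\ge1$. Moreover $\lambda_n>0$.*

*If $\tau_r\ell_r<2$, then exactly one exceptional prime divisor $E$ has $\deg E>0$, and it satisfies $\deg E=1$ and $R_E=0$.*

*Proof.* By (1), $h^{r-1}\cdot Z\cdot F=a\ell_r>0$. So some exceptional $E$ has $\deg E>0$. The statements about $\tau_r\ell_r$ now follow from (4) and Lemma 3.

If $\lambda_n\le0$, the last index $r$ with $\lambda_r>0$ is a break with $\tau_r\le0$. This contradicts $\tau_r\ell_r\ge1$. ∎

## 4. The volume bound

Propositions 2 and 4 give
$$\lambda_1\cdots\lambda_r\le\lambda_{r+1}+\dots+\lambda_n\tag{5}$$
at every break. If $r<n$ is not a break, then $\lambda_r=\lambda_{r+1}$ and (5) is trivial.

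We need two estimates for $V$:
$$V\lambda_1\cdots\lambda_n\le(1+1/n)^n,\tag{6}$$
$$V\lambda_n\le2\ell_{n-1}\quad\text{if $n-1$ is a break}.\tag{7}$$

Inequality (6) is due to Bie and Yu, building on [LyZ]. To prove it, apply Lemma 1 to the diagonal curve in $\Lambda=Y=C\times X$, with
$$M=\mathrm{pr}_2^*H+\tfrac1n\mathrm{pr}_1^*(H|_C).$$
The normal bundle is $T_X|_C$. We have $M^{n+1}=(1+\frac1n)V(H\cdot C)$ and $M\cdot C=(1+\frac1n)(H\cdot C)$, and (6) follows.

In (7), $T$ is a curve and $\pi_*F\equiv(\ell_{n-1}/V)H$. The differential of $f$ gives a nonzero map of line bundles $(T_X/\mathcal F)|_C\to f^*T_T|_C$. Hence
$$\lambda_n(H\cdot C)\le2F\cdot C=2(\ell_{n-1}/V)(H\cdot C).$$

What remains is the classical argument for unit fractions [IK, So].

**Lemma 5.** *Let $v_1,\dots,v_r>0$, and put $e_j=\sum_{i\le j}(\lambda_i-v_i)$. Suppose $e_j\le0$ for $j<r$ and $e_r\ge0$. Then $\lambda_1\cdots\lambda_r\ge v_1\cdots v_r$, with equality only if $\lambda_i=v_i$ for all $i\le r$.*

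*Proof.* We have $\log x\ge1-1/x$, with equality only at $x=1$. Summation by parts gives
$$\sum_{i\le r}\log\frac{\lambda_i}{v_i}\ge\sum_{i\le r}\frac{\lambda_i-v_i}{\lambda_i}=\frac{e_r}{\lambda_r}+\sum_{j<r}e_j\Big(\frac1{\lambda_j}-\frac1{\lambda_{j+1}}\Big)\ge0.\qquad∎$$

It follows that
$$\tau_r\ge1/t_r\qquad(1\le r<n).\tag{8}$$
Indeed, let $r$ be the first index at which (8) fails. Lemma 5 with $v_i=1/s_i$ gives $\lambda_1\cdots\lambda_r\ge1/t_r>\tau_r$, contrary to (5).

**Proof of the bound in Theorem A.** Suppose first that $\lambda_{n-1}=\lambda_n$, and put $p=t_{n-2}\ge6$. By (8), Lemma 5 applies to
$$v=\Big(\frac1{s_1},\dots,\frac1{s_{n-2}},\frac1{2p},\frac1{2p}\Big).$$
It gives $\prod\lambda_i\ge1/(4p^3)$. By (6),
$$V<12p^3<2p^2(p+1)^2=2t^2.$$

Otherwise $n-1$ is a break. Apply (7), Proposition 2, and Lemma 5 with $v=(1/s_1,\dots,1/s_{n-1},1/t)$:
$$V\le\frac{2\ell_{n-1}}{\lambda_n}\le\frac2{\lambda_1\cdots\lambda_n}\le2t^2.\qquad∎$$

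If $V=2t^2$, then $\lambda$ equals this last vector $v$. Every $r<n$ is then a break, and $\lambda_1\cdots\lambda_r=\tau_r=1/t_r$. Propositions 2 and 4 give
$$\ell_r=t_r,\qquad\tau_r\ell_r=1\qquad(1\le r<n).\tag{9}$$

## 5. The equality case

The following lemma is a weighted analogue of the characterization of $\mathbb P^n$ by Seshadri constants; compare [LiZ]. Alternative (b) is needed only for Theorem C.

**Lemma 6.** *Let $z_1,\dots,z_n$ be local parameters at a smooth point $x\in X$. Let $w_1,\dots,w_n$ be positive integers with $w_n=1$, and put $d=1+\sum w_i$. Suppose that $V=d^n/\prod w_i$, and that every irreducible curve $\Gamma\ni x$ satisfies*
$$H\cdot\Gamma\ \ge\ d\sum_{p}\min_i\frac{\operatorname{ord}_pz_i}{w_i},\tag{10}$$
*where $p$ runs over the points above $x$ of the normalization of $\Gamma$. Suppose also that either*

*(a) $H\equiv dD$ for an integral Weil divisor $D$, or*

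*(b) $w_{n-1}=1$.*

*Then $X\simeq\mathbb P(1,w_1,\dots,w_n)$.*

*Proof.* Let $\beta:\hat X\to X$ be the weighted blow-up at $x$, with exceptional divisor $E$. Let $\nu=\operatorname{ord}_E$ be the weighted order, and let $I_k$ be the ideal $\{\nu\ge k\}$. The variety $\hat X$ is klt, and
$$K_{\hat X}=\beta^*K_X+(d-2)E,\qquad E\cdot(-E)^{n-1}=1/\textstyle\prod w_i.$$
The sum in (10) is the intersection number of $E$ with the strict transform of $\Gamma$. Since $-E$ is $\beta$-ample, (10) says that $N=\beta^*H-dE$ is nef.

Let $M\equiv\frac mdH$ be an integral Weil divisor, with $m\in\mathbb Z_{\ge0}$. We claim that
$$H^0(X,M)\longrightarrow\mathcal O_X(M)\otimes\mathcal O_X/I_{m+1}\quad\text{is bijective.}\tag{11}$$

For injectivity, let $B\equiv cH$ be an effective divisor. Then
$$0\le(\beta^*B-\nu(B)E)\cdot N^{n-1}=\big(c-\nu(B)/d\big)V.$$
So $\nu(B)\le cd$. In particular, a nonzero section of $M$ has weighted order at most $m$.

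For surjectivity, note that
$$\beta^*M-(m+1)E-K_{\hat X}\equiv\tfrac1d\,\beta^*H+\tfrac{m+d-1}d\,N$$
is nef and big. Vanishing and the Leray spectral sequence give $H^1(X,\mathcal O_X(M)\otimes I_{m+1})=0$. This proves (11).

Assume (a). By (11) there is $\sigma_0\in H^0(D)$ with $\sigma_0(x)\ne0$. Use it to trivialize $D$ near $x$. Again by (11), there are sections $\sigma_i\in H^0(w_iD)$ with weighted initial form $z_i$.

Give $\sigma_0$ degree $1$ and $\sigma_i$ degree $w_i$. The initial forms of the monomials of degree $m$ in $\sigma_0,\dots,\sigma_n$ are the monomials in $z$ of weight at most $m$, each occurring once. By (11), these monomials in the $\sigma_i$ form a basis of $H^0(mD)$. Thus
$$\bigoplus_{m\ge0}H^0(X,mD)=\mathbb C[\sigma_0,\dots,\sigma_n]$$
is a polynomial ring. Since $D$ is ample, taking Proj proves the lemma.

It remains to show that (b) implies (a). By (11), choose $g_1,g_2,g_3\in H^0(H)$ with initial forms $z_{n-1}^d$, $z_{n-1}^{d-1}z_n$ and $z_n^d$. Injectivity for $M=dH$ gives $g_2^d=g_1^{d-1}g_3$.

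The divisors of $g_1$ and $g_3$ attain equality in $\nu(B)\le cd$. So do all their components, which therefore pass through $x$. The two initial forms are coprime, so the two divisors have no common component. Hence $\operatorname{div}g_3$ is divisible by $d$. ∎

**Proof of the equality case in Theorem A.** Assume $V=2t^2$. The fibres through a general point $x$ form a flag of smooth varieties
$$\{x\}=F_0\subset F_1\subset\dots\subset F_{n-1}\subset F_n=X'.$$
Put $\ell_0=1$, $\ell_n=V$ and $d_r=\ell_r/\ell_{r-1}$. By (9), $d_r=s_r$ for $r<n$, and $d_n=2t$. We claim that
$$h|_{F_r}\equiv d_rF_{r-1}+Z_r,\qquad Z_r\ge0,\quad x\notin\operatorname{Supp}Z_r.\tag{12}$$

For $r=1$ this is clear. For $r=n$ it follows by pulling back $H\equiv2tD$, where $D=\pi_*F_{n-1}$.

Let $1<r<n$. The fibration for the break $r-1$ maps $F_r$ onto a curve, with $F_{r-1}$ as a fibre. In particular $F_{r-1}$ is nef on $F_r$. Restrict the relations (1) for the breaks $r$ and $r-1$ to $F_r$. They show that $h|_{F_r}$ and $F_{r-1}$ are both numerically equivalent to $\mathbb Q$-divisors supported in the exceptional divisors of $\pi$. So $h|_{F_r}-d_rF_{r-1}\equiv Z_r$ for a $\mathbb Q$-divisor $Z_r$ with such support.

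By (9) and Proposition 4, only one prime divisor of $F_r$ in that locus has nonzero intersection with $h^{r-1}$. It does not occur in $Z_r$, because
$$h^{r-1}\cdot Z_r=\ell_r-d_r\ell_{r-1}=0.$$
Hence $Z_r$ is exceptional over the normalization of $\pi(F_r)$, and $-Z_r$ is relatively nef. The negativity lemma gives $Z_r\ge0$. This proves (12).

Choose local parameters at $x$ with $F_r=\{z_{r+1}=\dots=z_n=0\}$. Put $d=2t$ and $w_r=d/d_r$. Then
$$w_n=1,\qquad 1+\sum w_r=d,\qquad V=\prod d_r=d^n/\prod w_r.$$
Given an irreducible curve $\Gamma\ni x$, let $\Gamma'\subset X'$ be its strict transform. Take the least $r$ with $\Gamma'\subset F_r$. By (12),
$$H\cdot\Gamma\ge d_r\,(F_{r-1}\cdot\Gamma')_{F_r}\ge d\sum_p\frac{\operatorname{ord}_pz_r}{w_r}.$$
So (10) holds, and Lemma 6(a) applies. This completes the proof of Theorem A. ∎

## 6. The optimal gap

As in [BY], the last step of the argument uses the different of a divisor. We also use it one dimension lower, in place of the index theorem for threefolds. Put
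$$\mathcal N=\Big\{\frac{ij}{i+j}:i,j\in\mathbb Z_{\ge1}\Big\}\cup\Big\{\frac j4:j\in\mathbb Z_{\ge4}\Big\}.$$

**Lemma 7.** *Let $W$ be a projective canonical variety of dimension $k\ge2$, with an ample Cartier divisor $L$. Let $S$ be a $\mathbb Q$-Cartier prime divisor with normalization $S^\nu$. Then*
$$(K_W+S)\cdot S\cdot L^{k-2}-K_{S^\nu}\cdot L^{k-2}$$
*is a finite, possibly empty, sum of elements of $\mathcal N$.*

*Proof.* This number is the degree of the different. It equals $\sum_\Sigma c_\Sigma\,(L^{k-2}\cdot\Sigma)$, summed over the subvarieties $\Sigma\subset S$ of dimension $k-2$. The local contribution $c_\Sigma$ is computed on a general surface section, which is smooth or Du Val at the point in question.

On the minimal resolution of that point, write the pullback of $S$ as $\tilde S+\Theta$, with $\Theta$ exceptional. The resolution is crepant. By adjunction, $c_\Sigma$ is therefore $-\Theta^2$ plus twice the sum of the delta invariants of $\tilde S$ over the point.

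The divisor $\Theta$ lies in the dual of the root lattice, and the root lattice is even. So $-\Theta^2$ exceeds the minimal norm in its coset by an even nonnegative integer. The nonzero minimal norms are $ij/(i+j)$ for $A_{i+j-1}$; $1$ and $j/4$ for $D_j$; $4/3$ for $E_6$; and $3/2$ for $E_7$ [CS, Chapter 4]. These numbers, and $2$, belong to $\mathcal N$. ∎

**Lemma 8.** *A sum of elements of $\mathcal N$ lying in $(0,\frac23)$ equals $\frac12$. A sum lying in $(2,2+\frac1{37}]$ equals $2+\frac1{42}$.*

*Proof.* The elements of $\mathcal N$ below $\frac{14}9$ are the numbers $1-\frac1k$ with $k\ge2$, together with $1,\frac65,\frac54,\frac43,\frac{10}7,\frac32$. This proves the first assertion.

For the second, the least element above $2$ is $\frac{21}{10}$, so there are at least two terms. A sum is either $2$ or at least $\frac{13}6$ if it has four or more terms, or three terms of which one is $\ge1$, or two terms that are both $\ge1$. Two cases remain.

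* The sum is $y+(1-\frac1k)$ with $y\in\{\frac65,\frac54,\frac43,\frac{10}7,\frac32\}$. The least positive excesses over $2$ are respectively $\frac1{30},\frac1{20},\frac1{12},\frac2{21},\frac16$. All are too large.
* The excess over $2$ is $1-\frac1i-\frac1j-\frac1k$. As in Hurwitz's theorem on automorphisms of curves, its two least positive values are $\frac1{42}$ and $\frac1{24}$. ∎

**Proof of Theorem B.** Assume $V>2646$, and put $\tau=\lambda_4$.

If $\tau\ge\frac1{12}$, apply Lemma 5 with $v=(\frac12,\frac13,\frac1{12},\frac1{12})$. Then (6) gives $V<2110$. So $\tau<\frac1{12}$. Since $\lambda_3+\lambda_4\ge\frac16$ by (8), the index $3$ is a break. Put $\ell=\ell_3$.

Lemma 5 with $v=(\frac12,\frac13,\frac16-\tau)$, Proposition 2 and (7) give
$$\ell\le\frac{36}{1-6\tau},\qquad V\le\frac{2\ell}\tau\le\frac{72}{\tau(1-6\tau)}.$$
The last expression is at most $2304$ on $[\frac1{24},\frac1{12}]$. Thus $\tau<\frac1{24}$, and so $\tau\ell<2$. Also $V\le2\ell/\tau\le2\ell^2$, so $\ell\ge37$.

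Let $L$ be the pullback of $H$ to the normalized leaf $G$. By Proposition 4, the effective divisor $R|_F$ is exceptional over $G$. By (3), $K_G\sim-L$, and $R|_F$ is the discrepancy divisor of $F\to G$. So $G$ is canonical.

Proposition 4 also shows that the pushforward of $Z|_F$ to $G$ is supported on one prime divisor $B$, with $L^2\cdot B=1$. By (1), $B$ is $\mathbb Q$-Cartier and $L\equiv\ell B$.

On a resolution of $B$, the pullback of $L$ is nef with $L^2=1$. Hence $K\cdot L=2g-3$ for an integer $g$. We have $g\ge0$: this is clear if $p_g>0$, and otherwise it follows from $0\le h^0(K+L)=\chi(\mathcal O)+g-1$.

By Lemma 7 for $B\subset G$, the number $2-2g+1/\ell$ is a sum of elements of $\mathcal N$. Lemma 8 forces $g=0$ and $\ell=42$.

Finally apply Lemma 7 to $D=\pi(F)\subset X$. Since $D\equiv(\ell/V)H$ and $K_G\sim-L$, the resulting number is
$$D^2\cdot H^2=42^2/V<2/3.$$
By Lemma 8 it equals $\frac12$. So $V=3528$, and Theorem A applies. ∎

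## 7. Terminal fourfolds

We prove Theorem C. Let $X$ be a terminal fourfold with $V\ge648$. Now $R_E\ge1$ for every exceptional prime divisor $E$.

### Step 1. Integrality

*If $M\equiv cH$ is an integral Weil divisor, then $c^3V\in\mathbb Z$.*

This observation is from [BY]. For $m\gg0$, a general $S\in|mH|$ is a terminal Gorenstein threefold. On such a threefold every $\mathbb Q$-Cartier Weil divisor is Cartier [Ka, Lemma 5.1]. So $mc^3V=(M|_S)^3$ is an integer for all large $m$, and the claim follows.

In particular, if $r$ is a break and $\lambda_1+\dots+\lambda_r$ has denominator $q$ in lowest terms, then $q^3\mid V$.

### Step 2. We have $\lambda_1\le\frac13$ and $\lambda_1+\lambda_2<\frac23$

Suppose $1$ is a break. By (3) and Lemma 3, $\deg K_F<0$. So $F\simeq\mathbb P^1$ and $\ell_1=2+R\cdot F\ge3$. Proposition 2 gives $\lambda_2<\lambda_1\le\frac13$.

If $\lambda_1=\lambda_2=\lambda_3$, then $\lambda_1<\frac13$ because $\lambda_4>0$.

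The remaining case is $\lambda_1=\lambda_2>\lambda_3$. Then $F$ is a surface; put $L=h|_F$. The divisor $K_F+L\sim R|_F$ is big, because $R\ge\varepsilon Z$ for some $\varepsilon>0$ and $Z|_F\equiv aL$.

Successively contract $(-1)$-curves of $L$-degree zero until none remain. This preserves $L^2$, the number $(K+L)\cdot L$, and the bigness of $K+L$. It also makes $K+L$ nef. Indeed, a curve of negative $(K+L)$-degree would have negative square and negative $K$-degree, so it would be a $(-1)$-curve of $L$-degree zero.

Thus $(K+L)^2\ge1$, and the Hodge index theorem gives $(K+L)\cdot L\ge\sqrt{\ell_2}$. By (4) and Lemma 3, $\tau_2\ell_2>\sqrt{\ell_2}$. Proposition 2 now gives
$$1-2\lambda_1=\tau_2>\ell_2^{-1/2}\ge\lambda_1,$$
so $\lambda_1<\frac13$.

### Step 3. We have $V=648$ and $\lambda=(\frac13,\frac29,\frac29,\frac29)$

By Step 2, $\lambda$ lies in the simplex with vertices
$$(\tfrac14,\tfrac14,\tfrac14,\tfrac14),\quad(\tfrac13,\tfrac29,\tfrac29,\tfrac29),\quad(\tfrac13,\tfrac13,\tfrac16,\tfrac16),\quad(\tfrac13,\tfrac13,\tfrac13,0).$$
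By log-concavity, $\lambda_1\lambda_2\lambda_3\ge\frac1{64}$.

Suppose $3$ is a break. Then $\ell_3\le64$ by Proposition 2. Step 1 for $\pi_*F\equiv(\ell_3/V)H$ gives $V^2\le\ell_3^3$, so $V\le512$. Hence $\lambda_3=\lambda_4$.

Suppose $2$ is a break, and put $u=\lambda_1+\lambda_2\in(\frac12,\frac23)$. Since $\lambda_1\lambda_2\ge\frac13(u-\frac13)$, inequality (6) gives
$$V\le\frac{5625}{64(3u-1)(1-u)^2}<792.$$
So the denominator $q$ of $u$ is at most $9$. Each of the four possible values is contradictory:

| $u$ | $3/5$ | $4/7$ | $5/8$ | $5/9$ |
|---|---|---|---|---|
| upper bound for $V$ | $686$ | $669$ | $714$ | $667$ |
| least multiple of $q^3$ that is $\ge648$ | $750$ | $686$ | $1024$ | $729$ |

Thus $\lambda_2=\lambda_3=\lambda_4$, and (6) reads
$$V\le\frac{16875}{256\,\lambda_1(1-\lambda_1)^3}<668.$$
The value $\lambda_1=\frac14$ gives $V\le625$, so $1$ is a break. Then $\lambda_1\in(\frac14,\frac13]$ has denominator at most $8$, so it is $\frac27$ or $\frac13$. No multiple of $343$ lies in $[648,667]$. Hence $\lambda_1=\frac13$ and $27\mid V$, which gives $V=648$. Also $\ell_1=3$, by Step 2 and Proposition 2.

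This proves the bound. To identify $X$, we check (10) for the weights $(2,1,1,1)$.

### Step 4. A divisor on the space of leaves

Take $T$ to be a resolution of the closure of the family of general leaves in the Hilbert scheme of $X$. Let $U\to T$ be the resulting flat family of curves, and take $X'$ to be a resolution of $U$. Put
$$P=f_*(h^2)\in\operatorname{Pic}T.$$
For a smooth projective curve $C'$ mapping to $T$, flatness gives $P\cdot C'=H^2\cdot(U\times_TC')\ge0$. So $P$ is nef. Multiplying (1) by $h$ and pushing forward shows that $aP-3A$ is $\mathbb Q$-effective. So $P$ is big.

Both outer terms of (2) now equal $3(H\cdot C)$. Hence $f^*P\cdot C=h_Y^2=3(H\cdot C)$, that is, $\pi_*f^*P\equiv3H$. By the negativity lemma,
$$3h\equiv f^*P+Z',\qquad Z'\ge0\ \text{ and $\pi$-exceptional}.\tag{13}$$
The Hodge index inequality for nef divisors [La, §1.6] gives
$$(P^3)^2=\big(h^2\cdot(f^*P)^2\big)^2\ge(h^3\cdot f^*P)\big(h\cdot(f^*P)^3\big)=3V\cdot3P^3.$$
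Thus $P^3\ge9V=18^3$.

### Step 5. The Seshadri constant of $P$

Take $C$ through a very general point $x$, and put $y=f(x)$. We show that
$$P\cdot\gamma\ge18\operatorname{mult}_y\gamma\quad\text{for every curve }\gamma\subset T.\tag{14}$$

We use the jet filtration of [LyZ]. Let $W=H^0(T,mP)$. Let $b_j$ be the dimension of the space of degree-$j$ leading forms at $y$ of sections in $W$. Since $y$ is very general, all jet evaluation maps have constant rank near $y$.

The kernels of the pulled-back jet maps filter the trivial bundle $W\otimes\mathcal O_C$. The $j$-th quotient has rank $b_j$ and embeds in
$$\operatorname{Sym}^j(T_X/\mathcal F)^*|_C\otimes\mathcal O_C(mf^*P).$$
This bundle is semistable of slope $(3m-\frac29j)(H\cdot C)$. The degrees of the quotients add up to zero, so $\sum jb_j\le\frac{27}2m\dim W$. Using $P^3\ge18^3$, we get
$$\sum_j(18m-j)\,b_j\ \ge\ \tfrac92m\dim W\ \ge\ \frac{(18m)^4}{24}-O(m^3).\tag{15}$$

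Let $k=k(m)$ be the least integer such that $W$ does not generate $k$-jets at $y$. By constancy of rank, $W$ is killed near $y$ by a differential operator of order $k$. By minimality of $k$, we may take its symbol $\sigma$ at $y$ to be nonzero.

Every leading form of degree $j\ge k$ is then killed by the constant-coefficient operator $\sigma(\partial)$. This operator maps forms of degree $j$ onto forms of degree $j-k$, since it is dual to multiplication by $\sigma$. Hence
$$b_j\le\binom{j+2}2-\binom{j-k+2}2\qquad(j\ge k).$$
If $k\le18m$, the left side of (15) is therefore at most
$$\frac{(18m)^4-(18m-k)^4}{24}+O(m^3).$$
Comparing the two estimates gives $\liminf k(m)/m\ge18$.

Let $\gamma\ni y$ be an irreducible curve. Since $W$ generates $(k-1)$-jets, some member of $|mP|$ has multiplicity $k-1$ at $y$ and does not contain $\gamma$. So $mP\cdot\gamma\ge(k-1)\operatorname{mult}_y\gamma$. Letting $m\to\infty$ proves (14).

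### Step 6. Conclusion

Let $z_2,z_3,z_4$ be the pullbacks of local parameters at $y$. Complete them by $z_1$ to local parameters at $x$. Take $w=(2,1,1,1)$, so that $d=6$ and $V=d^4/\prod w_i$.

For the leaf through $x$, both sides of (10) equal $3$. Let $\Gamma\ni x$ be any other irreducible curve, with strict transform $\Gamma'$. By (13) and (14),
$$H\cdot\Gamma\ge\tfrac13\,P\cdot f_*\Gamma'\ge6\operatorname{mult}_y(f_*\Gamma')\ge6\sum_p\min_{i\ge2}\operatorname{ord}_pz_i .$$
So (10) holds, and Lemma 6(b) gives $X\simeq\mathbb P(1,1,1,1,2)$. ∎
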